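# Bressoud's generalized Borwein conjecture holds for all sufficiently large K

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bressoud conjectured in 1996 that a family of finite Jacobi triple product sums $G(N,M;\alpha,\beta,K)$ has nonnegative coefficients. We prove the conjecture for every $K$ larger than an absolute constant, with no further restriction on $N,M,\alpha,\beta$. We also show that the Borwein-type sign pattern conjectured for $(q^a,q^{K-a};q^K)_n$ has at most finitely many exceptions $(K,a,n)$. A short independent argument proves the unimodality conjecture of Schlosser and Zhou.

## 1. Introduction

We use standard $q$-series notation. The Gaussian polynomial ${L\brack k}$ is zero unless $0\le k\le L$. We write $P\succeq P'$ if $P-P'$ has nonnegative coefficients.

Which positivity properties of Jacobi's triple product identity survive when the sum is made finite? For sharp truncations, studied by Andrews and Merca [2] and by Schlosser and Zhou [13], the main nonnegativity conjectures are now theorems. They are due to Mao [12] and Yee [19] and, in Merca's stronger form, to Ding and Sun [8] and Zhou [20].

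An older form of the question has remained open. Here the sum is cut off by Gaussian polynomials:

$$G(N,M;\alpha,\beta,K;q)=\sum_{j\in\mathbb Z}(-1)^jq^{Kj((\alpha+\beta)j+\alpha-\beta)/2}{M+N\brack N-Kj}.$$

**Conjecture (Bressoud [6, Conjecture 6]).** *Let $K$ be a positive integer, and let $N,M,K\alpha,K\beta$ be nonnegative integers with*

$$1\le\alpha+\beta\le 2K-1,\qquad \beta-K\le N-M\le K-\alpha,$$

*the first two inequalities being strict when $K=2$. Then $G(N,M;\alpha,\beta,K;q)\succeq0$.*

### Previous results

For integers $\alpha,\beta$, the polynomial $G$ counts partitions with prescribed hook differences [1]. The conjecture is therefore about fractional $\alpha,\beta$, for which no general combinatorial model is known.

Special families, with $\alpha,\beta,K$ and $N-M$ tied by explicit relations, were settled by Ismail, Kim and Stanton [10], Warnaar [18], Berkovich and Warnaar [5], Berkovich [3], and Berkovich and Dhar [4]. Three families with $K=3$ form the first Borwein conjecture, proved analytically by Wang [16]. That method has since been applied to other fixed products by Wang and Krattenthaler [17] and Ma [11]. To my knowledge, Bressoud's conjecture was not known in full for any $K\ge3$.

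### New results

**Theorem 1.** *There is an absolute constant $K_0$ such that Bressoud's conjecture holds for every $K\ge K_0$ and all $N,M,\alpha,\beta$ that it allows.*

Ismail, Kim and Stanton [10] conjectured the following sign pattern for all odd $K$. The case $K=3$ is the first Borwein conjecture.

**Theorem 2.** *Let $K\ge3$ be odd, $0<a<K$, $\gcd(a,K)=1$, and write $(q^a,q^{K-a};q^K)_n=\sum_m c_mq^m$. For all but finitely many triples $(K,a,n)$,*

$$(-1)^hc_m\ge0\qquad\text{whenever } m\equiv ah \pmod K\text{ and } |h|<K/2 .$$

*There are no exceptions with $K\ge K_0$.*

The last result is the conjecture posed in [13].

**Theorem 3.** *For $k\ge0$ and $n\ge1$, the coefficient of $q^n$ in*

$$\frac{(-1)^k}{(z,q/z,q;q)_\infty}\sum_{j=0}^k(-1)^jq^{j(j+1)/2}z^{-j}(1-z^{2j+1})$$

*is a Laurent polynomial in $z$ with nonnegative, symmetric and unimodal coefficients.*

No computer calculation is used. The constant $K_0$ is effective, but I have not computed it, and the proof would give a very large value. Bressoud's conjecture for small $K$ remains open.

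### Method

The sum $G$ can be exponentially smaller than its central term, and the estimates must be uniform in five parameters. We do not seek a uniform asymptotic formula. Instead we show that, near the relevant real point, $G/{M+N\brack N}$ is a *positive mixture of zero-free functions* of controlled total mass. Each member of the mixture has its own saddle point, and contributes positively up to a negligible error.

In the hardest range the mixture is a sum over the paths of a Markov chain. The chain acts on Gaussian polynomials in base $q^K$, in the spirit of Bailey's lemma. Fractional exponents are absorbed by Bochner subordination.

## 2. Reductions

Put $L=M+N$ and

$$\alpha^*=K-\alpha+M-N,\qquad \beta^*=K-\beta+N-M .$$

For $K\ge3$, Bressoud's inequalities say that $\alpha,\beta,\alpha^*,\beta^*\ge0$, $\alpha+\beta\ge1$ and $\alpha^*+\beta^*\ge1$. They imply $|N-M|\le K$. We call parameters satisfying the hypotheses of the conjecture *admissible*. Define

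$$e_j=K\alpha\tbinom{j+1}2+K\beta\tbinom j2,\qquad x_j=Kj+\tfrac{M-N}2,\qquad T_j=q^{e_j}{L\brack L/2+x_j},$$

so that $G=\sum(-1)^jT_j$. Define $e_j^*$ in the same way from $\alpha^*,\beta^*$. Then

$$e_j+e_j^*=x_j^2-x_0^2 .\tag{1}$$

In particular $|x_j|\ge|x_0|$. Two symmetries preserve admissibility.

- **(S1)** Replacing $(N,M,\alpha,\beta)$ by $(M,N,\beta,\alpha)$ replaces $T_j$ by $T_{-j}$.
- **(S2)** Replacing $(\alpha,\beta)$ by $(\alpha^*,\beta^*)$ replaces $T_j(q)$ by $q^{MN}T_j(1/q)$.

**Lemma 4.** *For admissible parameters, $T_0\succeq T_j$ for every $j$.*

*Proof.* For $1\le k\le L/2$, the difference ${L\brack k}-{L\brack k-1}$ counts standard tableaux of shape $(L-k,k)$ by major index [14, Corollary 7.21.5]. Hence $T_0\succeq q^{-e_j}T_j$. By Sylvester's theorem [15], the coefficients of $T_0$ are nondecreasing up to degree $MN/2$. So for $n\le MN/2$,

$$[q^n]T_0\ge[q^{n-e_j}]T_0\ge[q^n]T_j .$$

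The other degrees follow from (S2). ∎

Sections 3–6 prove the following statement.

**Proposition 5.** *Let $K$ exceed a suitable absolute constant. Suppose the parameters are admissible, $M,N\ge K$, and $\alpha,\beta,\alpha^*,\beta^*>0$. Then $[q^n]G>0$ for $K/2\le n\le MN/2$.*

*Proof of Theorem 1 from Proposition 5.* Fix a large $K$ and use induction on $L$. If $\min(M,N)<K$, at most one $j\ne0$ has $T_j\ne0$, and Lemma 4 applies. Assume $M,N\ge K$.

Suppose one of $\alpha,\beta,\alpha^*,\beta^*$ vanishes. By symmetry we may take $\alpha=0$. Then $\beta\ge1$ and $\alpha^*$ is an integer. If $\alpha^*=0$, then $T_j=T_{1-j}$ and $G=0$. If $\alpha^*\ge1$, the $q$-Pascal rule gives, as in [1],

$$G(N,M;\alpha,\beta)=G(N,M-1;\alpha,\beta)+q^MG(N-1,M;\alpha+1,\beta-1).$$

Both terms on the right are admissible, so induction applies.

Now suppose all four numbers are positive. By (S2) it suffices to treat $n\le MN/2$. We have $e_1+e_{-1}\ge K$, and $e_j\ge K$ for $|j|\ge2$. So for $n<K/2$ at most one $j\neq0$ contributes, and Lemma 4 applies. Proposition 5 covers the rest. ∎

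## 3. Estimates for Gaussian polynomials

In Sections 3–6 the parameters satisfy the hypotheses of Proposition 5. The positive constants $c,C$, and the constants in $O(\cdot)$ and $\asymp$, are absolute. The symbol $o(1)$ denotes a quantity bounded by a function of $K$ alone that tends to $0$ as $K\to\infty$.

The hypotheses give $K\alpha,K\beta\ge1$, and

$$L/3\le M,N\le 2L/3,\qquad e_j\ge j^2,\qquad e_j+e_j^*\le2K^2e_j .\tag{2}$$

Write $q=e^{-\tau}$ and

$$B(\tau)={L\brack N},\qquad b(\tau)=\log B(\tau),\qquad R(\tau)=G/B(\tau).$$

Let $t$ be any number in $[0,2/\sqrt K]$, and put

$$\ell=\min(L,1/t),\qquad r=K^{-1/8}/\ell,\qquad D=\{\tau:|\tau-t|<r\},\qquad W=\ell^3r^2=\ell K^{-1/4}.$$

Then $\ell\ge\sqrt K/2$ and $W\ge\sqrt{\ell/2}$. In particular $\log K=O(\log\ell)$ and $\log \ell=o(W)$.

**Lemma 6.** *The function $B$ has no zero in $D$. Moreover $V:=b''(t)\asymp\ell^3$, and $b''=(1+o(1))V$ on $D$.*

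*Proof.* With $\eta(w)=(w/2)^2/\sinh^2(w/2)$, the product formula for $B$ gives

$$b''(\tau)=\tau^{-2}\sum_{u=1}^M\bigl(\eta(u\tau)-\eta((N+u)\tau)\bigr).$$

Consider the larger disc $|\tau-t|\le1/(2\ell)$. If $\ell=L$, then $|\tau|L\le3/2$ there, and we use $\eta(w)=1+O(|w|^2)$. If $\ell=1/t$, then $\operatorname{Re}\tau\ge t/2$, and we use $\eta(u\tau)=O(e^{-cut})$. In both cases $B\neq0$ and $b''=O(\ell^3)$ on this disc. Cauchy's estimate gives $b'''=O(\ell^4)$ on $D$.

The function $\eta$ decreases on $[0,\infty)$, and $-\eta'(w)\ge cw$ on $[0,1]$. At $\tau=t$ every summand is therefore nonnegative, and those with $u\le\ell/3$ are at least $c(\ell t)^2$. Thus $V\ge c\ell^3$, also at $t=0$ by continuity. The last claim follows from $r\ell=o(1)$. ∎

**Lemma 7.** *For $r/4\le|\theta|\le\pi$ we have $|G(e^{-t-i\theta})|\le B(t)e^{-cW}$.*

*Proof.* By (2), the sum of $e^{-te_j}$ over the $j$ with $T_j\ne0$ is $O(\ell)$. So it suffices to prove the bound for each ${L\brack k}$ with $0\le k\le\min(M,N)$.

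At $q=e^{-t}$, the ratio ${L\brack u}/{L\brack u-1}$ is at least $1$ for $u\le L/2$. It is at least $1+q^u\ge1+e^{-1}$ for $u\le\ell/3$. So if $k<\ell/4$, then $|{L\brack k}|\le B(t)e^{-c\ell}$ on the whole circle.

Let $k\ge\ell/4$. We use

$$q^{\binom k2}{L\brack k}=[z^k]\prod_{u=0}^{L-1}(1+zq^u).$$

Choose $\rho>0$ so that the numbers $p_u=\rho e^{-ut}/(1+\rho e^{-ut})$ sum to $k$. A sum of independent Bernoulli variables with these means has variance $O(\ell)$. Its mean $k$ is an integer, hence a mode by Darroch's theorem [7]. By Chebyshev's inequality it takes the value $k$ with probability at least $c/\sqrt\ell$. Cauchy's estimate on $|z|=\rho$ now gives

$$\left|{L\brack k}_{e^{-t-i\theta}}\right|\le C\sqrt\ell\,{L\brack k}_{e^{-t}}\max_\varphi\exp\Bigl(-\sum_up_u(1-p_u)\bigl(1-\cos(\varphi-u\theta)\bigr)\Bigr).$$

Both $\sum p_u$ and $\sum(1-p_u)$ are at least $\ell/4$, while $\sum_{u<L} e^{-ut}\le2\ell$. Hence $\rho\ge1/8$ and $\rho e^{-(L-1)t}\le8$, so $\rho e^{-ut}\in[1/8,8]$ for some $u$. It follows that $p_u(1-p_u)\ge c$ for $m=\lfloor\ell\rfloor$ consecutive indices. Summing over them,

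$$\sum_u\bigl(1-\cos(\varphi-u\theta)\bigr)\ge m-\left|\frac{\sin(m\theta/2)}{\sin(\theta/2)}\right|\ge cm\min(1,m^2\theta^2)\ge cW .$$

Finally, ${L\brack k}_{e^{-t}}\le B(t)$. ∎

## 4. From mixtures to coefficients

An *atom* is a bounded holomorphic function on $D$ that has no zeros and is positive on $D\cap\mathbb R$. A *mixture of mass at most $m$* is a function $\int w_\omega\,d\mu(\omega)$, where $\mu$ is a positive measure, the $w_\omega$ are a measurable family of atoms, and

$$\int\sup_D|w_\omega|\,d\mu(\omega)\le m .$$

Sums and products of mixtures are mixtures, and the mass bounds add and multiply respectively.

**Proposition 8.** *Let $E=C_0(\log\ell+\ell K^{-1/2})$, where $C_0\ge1$ is a suitable absolute constant. For large $K$ and every $t\in[0,2/\sqrt K]$, the function $R$ is a mixture of mass at most $e^E$, and $R(t)\ge e^{-E}$.*

This is proved in Sections 5 and 6. Note that $E=o(W)$.

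*Proof of Proposition 5 from Proposition 8.* The function $-b'$ decreases from $MN/2$ to $0$ on $[0,\infty)$. Choose $t\ge0$ with $-b'(t)=n$. If $t>0$, then

$$\frac K2\le n\le\sum_{u\ge1}\frac u{e^{ut}-1}\le\frac{\pi^2}{6t^2},$$

so $t\le2/\sqrt K$.

Write $R=\int w\,d\mu$, normalized so that $\sup_D|w|=1$ and $\mu$ has total mass at most $e^E$. For each atom $w$ put

$$h(\tau)=b(\tau)-b(t)+n(\tau-t)+\log w(\tau),\qquad I(w)=\int_{-r/4}^{r/4}e^{h(t+i\theta)}\,d\theta .$$

The number $I(w)$ is real. Cauchy's formula and Lemma 7 give

$$\frac{2\pi\,[q^n]G}{B(t)e^{nt}}=\int I(w)\,d\mu+O(e^{-cW}).\tag{3}$$

Let $\lambda=-\log w(t)\ge0$. The function $-\log w$ has nonnegative real part on $D$. By the Herglotz representation, on $|\tau-t|\le r/2$ we have

$$|w|\le e^{-\lambda/3},\qquad(\log w)'=O(\lambda/r),\qquad(\log w)''=O(\lambda/r^2).$$

If $\lambda>\sqrt{EW}$, then $|I(w)|\le e^{-\sqrt{EW}/3}$, because $|B(t+i\theta)|\le B(t)$.

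Suppose $\lambda\le\sqrt{EW}=o(W)$. Since $Vr^2\asymp W$, we have $h''=(1+o(1))V$ on $|\tau-t|\le r/2$. Also $h(t)=-\lambda$ and $h'(t)=O(\lambda/r)$. So $h$ has a real critical point $t'=t+o(r)$, with $-2\lambda\le h(t')\le0$, and

$$h(\tau)=h(t')+\tfrac12(1+o(1))V(\tau-t')^2 .$$

Move the segment of integration to $\operatorname{Re}\tau=t'$. The horizontal sides contribute $O(e^{-cW})$. The new segment contributes $(1+o(1))\sqrt{2\pi/V}\,e^{h(t')}$.

In both cases, therefore,

$$I(w)\ge V^{-1/2}w(t)^2-2e^{-\sqrt{EW}/3}.$$

By Cauchy–Schwarz, $\int w(t)^2d\mu\ge R(t)^2e^{-E}\ge e^{-3E}$. Also $V^{-1/2}\ge e^{-2E}$. So the right side of (3) is at least

$$e^{-5E}-2e^{E-\sqrt{EW}/3}-O(e^{-cW}).$$

This is positive, because $E\to\infty$ and $E=o(W)$. ∎

## 5. The middle range

We prove Proposition 8 when $K^{-1/10}\le tL\le K^{1/10}$. In this range

$$r\le K^{-1/40}\min(t,1/L),\qquad \max(L,1/t)\le K^{1/10}\ell .\tag{4}$$

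In particular $\operatorname{Re}\tau>0$ on $D$. Put

$$y=K\tau,\qquad Q=e^{-y},\qquad[u]=2\sinh(uy/2),\qquad U_\gamma(j)=[j][j-\gamma].$$

### Step 1. Factoring the terms

Let $k_0=\lfloor N/K\rfloor$ and $m_0=\lfloor M/K\rfloor$. A *state* is a pair of integers $s=(k,m)$ with $0\le k\le k_0$, $0\le m\le m_0$ and $|k-m|\le1$. Its size is $|s|=k+m\le L/K$. The pair $s_0=(k_0,m_0)$ is a state. Define

$$F_{k,m}(j)=\frac{(Q;Q)_k(Q;Q)_m}{(Q;Q)_{k-j}(Q;Q)_{m+j}}\qquad(-m\le j\le k),$$

and $F_{k,m}(j)=0$ for other $j$.

We have

$$\frac{T_j}{T_0}=q^{e_j}\prod_{u>N}\frac{1-q^{u-Kj}}{1-q^u}\prod_{v>M}\frac{1-q^{v+Kj}}{1-q^v}.$$

The factors indexed by multiples of $K$ multiply to $F_{s_0}(j)$.

For $\nu\ge1$, let $Ku_\nu$ be the $\nu$th integer above $N$ that is not divisible by $K$. Define $Kv_\nu$ in the same way from $M$. The integer $Ku_\nu$ is nondecreasing in $N$, and increases by $K$ when $N$ increases by $K$. Hence $\gamma_\nu=u_\nu-v_\nu$ lies in $[-1,1]$. Pairing the remaining factors gives

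$$H_\nu(j)=\frac{[u_\nu-j][v_\nu+j]}{[u_\nu][v_\nu]}=1-\frac{U_{\gamma_\nu}(j)}{[u_\nu][v_\nu]}\qquad(\nu\ge1).$$

Next let $\alpha_0=\min(\alpha,1-1/K)$ and $\beta_0=1-\alpha_0$. Since $\alpha+\beta\ge1$, we have $1/K\le\alpha_0\le\alpha$ and $1/K\le\beta_0\le\beta$. Therefore

$$q^{e_j}=Q^{\binom j2+\alpha_0j}H_0(j),\qquad H_0(j)=Q^{\sigma j(j-\gamma_0)/2},$$

with $\sigma=\alpha+\beta-1\ge0$ and some $\gamma_0\in[-1,1]$. Altogether,

$$R=\sum_{j=-m_0}^{k_0}(-1)^jQ^{\binom j2+\alpha_0j}F_{s_0}(j)\prod_{\nu\ge0}H_\nu(j).\tag{5}$$

Without the factors $H_\nu$, such a sum is evaluated by the $q$-binomial theorem:

$$g_{k,m}:=\sum_j(-1)^jQ^{\binom j2+\alpha_0j}F_{k,m}(j)=\frac{(Q;Q)_k(Q;Q)_m}{(Q;Q)_{k+m}}(Q^{\alpha_0};Q)_k(Q^{\beta_0};Q)_m .\tag{6}$$

Each $g_s$ is an atom.

### Step 2. Multiplication by $H_\nu$ is a Markov step

Let $\gamma\in[-1,1]$, let $(k,m)$ be a state, and put $d=k-m$. Omitting terms with coefficient zero, direct calculation gives

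$$[j-\gamma]=Q^{(d-\gamma)/2}[j-d]+Q^{(d-j)/2}[d-\gamma],$$

$$[j][j-d]\,F_{k,m}=[k][m]\,(F_{k,m}-F_{k-1,m-1}),$$

$$Q^{(d-j)/2}[j]\,F_{k,m}=Q^{-m/2}[k]\,(F_{k,m}-F_{k-1,m})\qquad(d\ge0).$$

If $\gamma\le d$, these combine to give

$$-U_\gamma F_{k,m}=Q^{(d-\gamma)/2}[k][m]\,(F_{k-1,m-1}-F_{k,m})+Q^{-m/2}[k][d-\gamma]\,(F_{k-1,m}-F_{k,m}).\tag{7}$$

Only states occur with nonzero coefficient, since $d>\gamma$ forces $d\ge0$. The two coefficients sum to $U_\gamma(k)$. If $\gamma>d$, we use the mirror image of (7) under $(j,\gamma,k,m)\mapsto(-j,-\gamma,m,k)$.

Let $\mathbf F(j)$ be the column vector $(F_s(j))_s$. Note that $\mathbf F(0)$ is the all-ones vector. We have constructed a matrix $\mathsf A_\gamma$, independent of $j$, with

$$\mathsf A_\gamma\mathbf F(j)=-U_\gamma(j)\mathbf F(j).$$

Its rows sum to zero. Each row has at most two nonzero off-diagonal entries. These are atoms, and they lead to states of smaller size, so $\mathsf A_\gamma$ is triangular. Its diagonal entry at $s=(k,m)$ is $-U_\gamma(j_s)$, where $j_s=k$ if $\gamma\le d$ and $j_s=-m$ otherwise.

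For $\nu\ge1$ put $\mathsf P_\nu=I+\mathsf A_{\gamma_\nu}/([u_\nu][v_\nu])$. Then

$$\mathsf P_\nu\mathbf F(j)=H_\nu(j)\mathbf F(j).\tag{8}$$

The diagonal entries $H_\nu(j_s)$ are atoms, because $u_\nu>k_0$ and $v_\nu>m_0$. So every nonzero entry of $\mathsf P_\nu$ is an atom, and $\mathsf P_\nu(t)$ is a stochastic matrix.

### Step 3. The fractional Gaussian factor

Take $\gamma=\gamma_0$ and $p_\xi=2\cosh\xi+2\cosh(\gamma y/2)$. Then

$$p_\xi+U_\gamma(j)=2\cosh\xi+2\cosh((j-\gamma/2)y).$$

For $|\operatorname{Im}w|<\pi$ we have $\int_0^\infty\frac{\sinh w}{\cosh\xi+\cosh w}\,d\xi=w$. Integrate this in $w$, and then integrate by parts in $\xi$. For $-m_0\le j\le k_0$ the imaginary parts involved are $o(1)$ by (4), and we obtain

$$\frac{y^2j(j-\gamma)}2=\int_0^\infty\log\frac{p_\xi+U_\gamma(j)}{p_\xi}\,d\xi=\int_0^\infty2\xi\sinh\xi\left(\frac1{p_\xi}-\frac1{p_\xi+U_\gamma(j)}\right)d\xi .$$

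Define

$$\mathsf C=\frac\sigma y\int_0^\infty2\xi\sinh\xi\,\Bigl((p_\xi I-\mathsf A_\gamma)^{-1}-p_\xi^{-1}I\Bigr)d\xi,\qquad\mathsf P_0=e^{\mathsf C}.$$

The integral converges, since the bracket decays like $p_\xi^{-2}$. We have $\mathsf C\mathbf F(j)=-\frac12\sigma yj(j-\gamma)\mathbf F(j)$. So (8) also holds for $\nu=0$, and the rows of $\mathsf C$ sum to zero. By triangularity,

$$\mathsf C_{ss}=-\tfrac12\sigma y\,j_s(j_s-\gamma).\tag{9}$$

For $s\ne s'$, the $(s,s')$ entry of the resolvent is a sum over chains $s=s^0,s^1,\dots,s^a=s'$ of strictly decreasing size. The term for such a chain is

$$\prod_{v=1}^a(\mathsf A_\gamma)_{s^{v-1}s^v}\Big/\prod_{v=0}^a\bigl(p_\xi-(\mathsf A_\gamma)_{s^vs^v}\bigr).\tag{10}$$

At $\tau=t$ these terms are nonnegative. Thus $\mathsf C(t)$ is a Markov generator, and $\mathsf P_0(t)$ is stochastic.

Equations (5), (6) and (8) now give the exact formula

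$$R=\sum_s(\mathsf P_0\mathsf P_1\mathsf P_2\cdots)_{s_0s}\;g_s .\tag{11}$$

Convergence of the product follows from the bounds in the next step.

### Step 4. Bounding the mass

Call an atom *regular* if it equals $1+o(1)$ times its value at $t$, throughout $D$. Sums of regular atoms are regular. So are products and quotients of boundedly many of them.

Put $X=K^{-1/80}/r$. By (4), $X\ge K^{1/80}\max(L,1/t)$. For $u>0$, the logarithmic derivative of $[u]$ with respect to $\tau$ is $O(Ku+1/t)$. Hence $y$, $[u]$ and $Q^{\pm u}$ are regular, uniformly for $0<u\le2X/K$. The same follows for $p_\xi$ and for the nonzero off-diagonal entries of every $\mathsf A_\gamma$.

Say that a constant nonnegative matrix $\widehat{\mathsf P}$ *controls* $\mathsf P$ if each $\mathsf P_{ss'}$ is a mixture of mass at most $4^{|s|-|s'|}\widehat{\mathsf P}_{ss'}$. This relation is preserved by matrix products.

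*The matrix $\mathsf P_0$.* A nonzero term (10), divided by $y$, consists of $2a+2\le4(|s|-|s'|)$ regular factors. So for $s\ne s'$, the entry $\mathsf C_{ss'}$ is a mixture of mass at most

$$2^{|s|-|s'|}\,\mathsf C_{ss'}(t)\le4^{|s|-|s'|}\cdot\tfrac12\mathsf C_{ss'}(t).$$

By (9), $\operatorname{Re}\mathsf C_{ss}\le\frac12\mathsf C_{ss}(t)$ on $D$. Now use the expansion

$$(e^{\mathsf C})_{ss'}=\sum_{\text{chains}}\ \prod_{v=1}^a\mathsf C_{s^{v-1}s^v}\int_{\substack{\theta_0+\dots+\theta_a=1\\ \theta_v\ge0}}\exp\Bigl(\sum_v\theta_v\mathsf C_{s^vs^v}\Bigr)d\theta_1\cdots d\theta_a .$$

The exponentials are atoms. Comparing term by term, $\mathsf P_0$ is controlled by the stochastic matrix $e^{\mathsf C(t)/2}$.

*The matrices $\mathsf P_\nu$ with $Ku_\nu\le X$.* The nonzero off-diagonal entries are regular. A diagonal entry has the form $1-p$, where $p$ is zero or regular and $0\le p(t)<1$. Thus $|1-p|\le1-p(t)/2$ on $D$. So $\mathsf P_\nu$ is controlled by the stochastic matrix $\frac12(I+\mathsf P_\nu(t))$.

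*The matrices $\mathsf P_\nu$ with $Ku_\nu>X$.* The entries of $\mathsf A_{\gamma_\nu}$ are $O(e^{CtL})$, while $|[u_\nu][v_\nu]|\ge ce^{3tKu_\nu/4}$. So $\mathsf P_\nu-I$ has entries $O(e^{-tKu_\nu/2})$, at most three of them nonzero in each row. Hence $\mathsf P_\nu$ is controlled by a matrix with row sums at most $1+O(e^{-tKu_\nu/2})$. The $Ku_\nu$ are distinct integers, so these errors sum to $O(t^{-1}e^{-K^{1/80}/2})=O(\ell/K)$.

Expand the product in (11) over sequences of states. The size drops at every change of state. So the sequences are eventually constant, and there are countably many. The constant tail of a sequence contributes a uniformly and absolutely convergent product of atoms, which is again an atom.

By (6), $g_s$ consists of $3|s|$ regular factors and $g_s(t)\le1$. Hence $\sup_D|g_s|\le2^{L/K}$. It follows that $R$ is a mixture of mass at most

$$8^{L/K}e^{O(\ell/K)}=e^{O(\ell K^{-9/10})}\le e^E .$$

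At $\tau=t$ the matrix product in (11) is stochastic. Therefore

$$R(t)\ge\min_sg_s(t)\ge2^{-L/K}(1-e^{-t})^2(e^{-Kt};e^{-Kt})_\infty^2\ge e^{-E}.$$

The last step uses (4) and $\log(e^{-Kt};e^{-Kt})_\infty\ge-\pi^2/(6Kt)$. This proves Proposition 8 in the middle range.

## 6. The outer ranges

Two ranges remain:

$$\text{(I)}\quad tL<K^{-1/10},\qquad\qquad\text{(II)}\quad tL>K^{1/10}.$$

On $D$ we have $|\tau|L=o(1)$ in range (I), and $|\tau-t|<K^{-1/8}t$ in range (II). We shall prove that in both ranges

$$e^{-E}\le|R(\tau)|\le e^E\qquad(\tau\in D).\tag{12}$$

This suffices. Together with Section 5, it shows that $R$ has no zero on $[0,2/\sqrt K]$. Section 5 also gives $R(1/L)>0$, so $R$ is positive on the whole interval. In the outer ranges $R$ is then itself an atom, and Proposition 8 follows.

Fix $\tau\in D$ and put $f(j)=T_j/T_0$. Define

$$(A,A')=\frac{2K}L(\alpha+\alpha^*,\ \beta+\beta^*)\ \text{ in (I)},\qquad(A,A')=tK(\alpha,\beta)\ \text{ in (II)}.$$

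By (S1) we may assume $A\le A'$. Put

$$\kappa=A+A',\qquad \Phi_0(z)=A\tbinom{z+1}2+A'\tbinom z2 .$$

Thus $\Phi_0(j)=2(e_j+e_j^*)/L$ and $\kappa=4K^2/L$ in (I), while $\Phi_0(j)=te_j$ and $\kappa\ge Kt$ in (II). In both ranges,

$$\frac\kappa{2K^2}\le A\le\frac\kappa2,\qquad\frac1\kappa\le\frac\ell K,\qquad\frac LK\ge\frac{K^{1/10}}\kappa .\tag{13}$$

### Step 1. A bound for every term

We claim that

$$|f(j)|\le e^{-\Phi_0(j)/3}\qquad(j\in\mathbb Z).\tag{14}$$

If $T_j$ is not the zero polynomial, then

$$q^{-e_j}f(j)=\prod_{x=|x_0|}^{|x_j|-1}\frac{1-q^{L/2-x}}{1-q^{L/2+x+1}} .$$

The logarithm of its modulus is minus the sum of the integrals of

$$\chi(u)=\operatorname{Re}\frac{\tau}{e^{u\tau}-1}$$

over the intervals $[L/2-x,L/2+x+1]\subset[1,L]$. By (1), these intervals have total length $e_j+e_j^*$.

In (I), $\chi(u)\ge(1-o(1))/L$ and $|q^{e_j}|=e^{o(e_j/L)}$. This gives (14).

In (II), if $ut\le K^{1/16}$, then $\tau/(e^{u\tau}-1)$ is $1+o(1)$ times its value at $t$, so $\chi(u)>0$. For larger $u$ we have $|\chi(u)|=o(t/K^2)$. By (2), $\log|f(j)|\le-(1-o(1))te_j$, which again gives (14).

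Since $\Phi_0(j)\ge\kappa\binom{|j|}2$, we get $|R|=O(1+1/\kappa)=O(\ell)$. This is the upper bound in (12). By (13), the lower bound will follow from

$$|R|\ge cK^{-2}e^{-C/\kappa}.\tag{15}$$

If $\kappa\ge K^{1/20}$, then (14) gives $|R|\ge1-e^{-A/3}-O(e^{-\kappa/6})\ge cK^{-2}$, as required.

From now on assume $\kappa<K^{1/20}$, and put

$$Z=\lceil K^{1/100}\max(1,1/\kappa)\rceil .$$

By (13), $KZ=o(L)$. Also $\kappa Z^2\ge K^{1/50}\max(1,1/\kappa)$. So any error $O(e^{-\kappa Z^2/12})$ is negligible compared with the right side of (15).

### Step 2. Analytic interpolation

We construct an even holomorphic function $h$ on $|x|\le3KZ$ such that ${L\brack L/2+x}$ is proportional to $e^{-h(x)}$ when $L/2+x\in\mathbb Z$, and

$$h''=\frac{4+o(1)}L\ \text{ in (I)},\qquad h''=o(t/K^2)\ \text{ in (II)}.\tag{16}$$

In (II), take $h(x)=-\sum_\pm\sum_{u\ge1}\log(1-q^{L/2+u\pm x})$. Then $h''=O(te^{-tL/4})$, which is enough.

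In (I), let $\varphi(w)=\log\frac{1-e^{-\tau w}}{\tau w}$, which is $o(1)$ on $|w|\le2L$. With $\psi=\Gamma'/\Gamma$, put

$$J(w,z)=\begin{cases}\psi(w)-\psi(w-z),&\operatorname{Re}w\ge0,\\ \psi(1-w)-\psi(1+z-w),&\operatorname{Re}w<0.\end{cases}$$

For $|w|=2L$ and $|z|\le L$, this is holomorphic in $z$ and is $O(1)$. At an integer $z=k\ge0$ it equals $\sum_{u=1}^k1/(w-u)$. Hence

$$\Lambda(z)=\frac1{2\pi i}\oint_{|w|=2L}\varphi(w)J(w,z)\,dw$$

is $o(L)$ on $|z|\le L$ and satisfies $\Lambda(k)=\sum_{u=1}^k\varphi(u)$. Take

$$h(x)=\sum_\pm\bigl(\log\Gamma(L/2\pm x+1)+\Lambda(L/2\pm x)\bigr).$$

Stirling's formula and Cauchy's estimate give (16).

Extend $e_j$ and $x_j$ polynomially to complex arguments, and put

$$\Phi(z)=\tau e_z+h(x_z)-h(x_0),$$

so that $f(j)=e^{-\Phi(j)}$. Write $\Phi(\frac12+z)=\mathcal E(z)+\mathcal O(z)$, with $\mathcal E$ even and $\mathcal O$ odd. Let $d=\alpha+\alpha^*=2x_{1/2}$. Since $h'$ is odd,

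$$\Phi''(z)=\tau K(\alpha+\beta)+K^2h''(x_z),\qquad\mathcal O'(z)=\tau K\alpha+\frac K2\int_{-d/2}^{d/2}h''(Kz+u)\,du .$$

Using (16) and $1/K\le\alpha\le d\le2K$, we find for $|z|\le2Z$ that

$$\mathcal E''(z)=(1+o(1))\kappa,\qquad\mathcal O'(z)=(1+o(1))A,\qquad\mathcal E(\tfrac12)=\mathcal O(\tfrac12).\tag{17}$$

The error in $\mathcal O'$ is small relative to $A$. This matters because $A$ can be much smaller than $\kappa$.

Put $\Psi(z)=2e^{-\mathcal E(z)}\sinh\mathcal O(z)$, so that $\Psi(m+\frac12)=f(-m)-f(m+1)$. By (14),

$$R=S+O(e^{-\kappa Z^2/12}),\qquad S=\sum_{m=0}^{Z-1}(-1)^m\Psi(m+\tfrac12).$$

By (13), it now suffices to show that $|S|\ge c\min(1,A)e^{-C/\kappa}$.

### Step 3. The lower bound for $S$

*Large $\kappa$.* We have

$$\Psi(m+\tfrac12)=f(-m)\bigl(1-e^{-2\mathcal O(m+1/2)}\bigr).$$

The last factor has modulus $\asymp\min(1,(m+1)A)$. Also $f(0)=1$ and $|f(-m)|\le e^{-\kappa m/6}$. So there is an absolute $\kappa_2$ such that the term $m=0$ dominates when $\kappa\ge\kappa_2$. Then $|S|\ge c\min(1,A)$.

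*Small $\kappa$.* Let $\kappa\le1$. By (17) and Rouché's theorem, there is a point $z_*=(1+o(1))i\pi/\kappa$ with $\mathcal E'(z_*)=i\pi$. Put $Y=\operatorname{Im}z_*$, so $Y=o(Z)$. Integrate the odd function $\Psi(z)/\cos\pi z$ around the rectangle with vertices $\pm Z\pm iY$. On the vertical sides $|\cos\pi z|\ge1$ and $|\Psi|\le e^{-\kappa Z^2/3}$. The residue theorem gives

$$S=\frac1{2i}\int_{-Z+iY}^{Z+iY}\frac{\Psi(z)}{\cos\pi z}\,dz+O(e^{-\kappa Z^2/12}).$$

On this segment write $z=z_*+\xi$ with $\xi$ real. Then

$$\frac1{\cos\pi z}=2e^{i\pi z}\bigl(1+O(e^{-1/\kappa})\bigr),$$

$$i\pi z-\mathcal E(z)=i\pi z_*-\mathcal E(z_*)-\tfrac12(1+o(1))\kappa\xi^2,$$

$$\sinh\mathcal O(z)=\sinh\mathcal O(z_*)+O(A|\xi|e^{\kappa|\xi|}).$$

Since $\mathcal O(z_*)=(1+o(1))i\pi A/\kappa$ and $A/\kappa\le\frac12$, we have $|\sinh\mathcal O(z_*)|\asymp A/\kappa$. So the integral equals

$$4e^{i\pi z_*-\mathcal E(z_*)}\sinh\mathcal O(z_*)\sqrt{2\pi/\kappa}\,\bigl(1+O(\sqrt\kappa)+o(1)\bigr).$$

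The exponent is $O(1/\kappa)$. Thus there is an absolute $\kappa_1>0$ such that $|S|\ge cAe^{-C/\kappa}$ when $\kappa\le\kappa_1$.

*The case $\kappa_1\le\kappa\le\kappa_2$.* Define $\Psi_0$ from $\Phi_0$ in the same way as $\Psi$ from $\Phi$. By (17), $\Psi(z)-\Psi_0(z)=o(A)e^{-cz^2}$ for $\frac12\le z\le Z$. Jacobi's triple product identity gives

$$S=(e^{-A},e^{-A'},e^{-\kappa};e^{-\kappa})_\infty+o(A).$$

The product is at least $cA$, since $A'\ge\kappa_1/2$.

This proves (15) and (12). The proofs of Proposition 8, Proposition 5 and Theorem 1 are complete. ∎

## 7. Proof of Theorem 2

Let $P_n(q)=(q^a,q^{K-a};q^K)_n$. The $q$-binomial theorem gives

$$P_n(q)=\sum_k(-1)^kq^{K\binom k2+ak}{2n\brack n-k}_{q^K}.$$

Writing $k=h+Kj$, we obtain

$$P_n(q)=\sum_{|h|<K/2}(-1)^hq^{K\binom h2+ah}\,G(n-h,n+h;\alpha_h,K-\alpha_h,K;q^K),\tag{18}$$

where $\alpha_h=h+\frac{K-1}2+\frac aK$. The terms with $|h|>n$ vanish. The others are admissible, since both $\alpha_h$ and $\alpha_h^*=h+\frac{K+1}2-\frac aK$ lie in $(0,K)$. Different $h$ give different residue classes of exponents modulo $K$. So Theorem 1 settles every $K\ge K_0$.

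It remains to treat fixed $K$ and $a$ and all large $n$. We follow the saddle point approach of [16, 17]. In this section constants may depend on $K$, and $o(1)$ refers to $n\to\infty$, uniformly in $m$.

Since $c_m=c_{Kn^2-m}$, we may assume $m\le Kn^2/2$. For $m\le Kn$, the number $c_m$ is a coefficient of $P_\infty$. As $n\to\infty$, the factor $G$ in (18) tends to

$$\frac{(p^{K\alpha_h},p^{K^2-K\alpha_h},p^{K^2};p^{K^2})_\infty}{(p;p)_\infty},\qquad p=q^K .$$

This has nonnegative coefficients, because the three residue classes are distinct when $K^2$ is odd. So we may assume $Kn<m\le Kn^2/2$.

Put $\phi=\pi/K$, $w_s=e^{-(s+1/2)\tau}$ for $0\le s<n$, and

$$\Pi(\tau)=\prod_s(1+2w_s\cos\phi+w_s^2).$$

Choose $t\ge0$ with $-(\log\Pi)'(t)=m/K$, and let $\ell=\min(n,1/t)$. Since $m/K=O(t^{-2})$, we have $\ell\ge c\sqrt n$. With $\rho_s=e^{-(s+1/2)t}$,

$$V:=(\log\Pi)''(t)\asymp\sum_s(s+\tfrac12)^2\rho_s\asymp\ell^3 .$$

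On $|\tau-t|\le1/(2\ell)$ the factors $1+e^{\pm i\phi}w_s$ are bounded away from zero, and $\log\Pi=O(\ell)$. So $(\log\Pi)'''=O(\ell^4)$ on the disc of half that radius.

Let $\tau=t+i\theta$ and $\delta=\frac12-\frac aK$. Cauchy's formula reads

$$c_m=\frac1{2\pi K}\sum_{\zeta^K=1}\zeta^{-h}\int_{-\pi}^{\pi}\Pi_\zeta(\tau)e^{m\tau/K}d\theta,\qquad\Pi_\zeta=\prod_s(1-\zeta e^{\delta\tau}w_s)(1-\zeta^{-1}e^{-\delta\tau}w_s).$$

**Negligible arcs.** The numbers $\lambda_s=2\rho_s/(1+\rho_s^2)\le1$ are nonincreasing, and $\sum\lambda_s\asymp\ell$. We use the inequalities

$$\log|1-w|\le\tfrac12\log(1+|w|^2)-\frac{\operatorname{Re}w}{1+|w|^2},\qquad\log(1+\lambda_s\cos\phi)\ge0.4\lambda_s .$$

Replacing the moduli $\rho_se^{\pm\delta t}$ by $\rho_s$ costs $O(t\sum\rho_s)=O(1)$. Hence

$$\log\frac{|\Pi_\zeta(\tau)|}{\Pi(t)}\le-\operatorname{Re}(\zeta e^{i\delta\theta})\sum_s\lambda_s\cos\bigl((s+\tfrac12)\theta\bigr)-0.4\sum_s\lambda_s+O(1).\tag{19}$$

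The sum of the first $k$ cosines is $\sin(k\theta)/(2\sin(\theta/2))$. By partial summation, the right side of (19) is at most $-c\ell$ when $|\theta|\ge C_1/\ell$, for a suitable $C_1$.

Now let $|\theta|\le C_1/\ell$. The sum of the first $k$ cosines is then at least $-k/4$, because $\sin x/x>-0.22$. So the right side of (19) is again at most $-c\ell$ when $\zeta=1$.

For any $\zeta$, the $s$th pair of factors of $\Pi_\zeta$ equals

$$1-2w_s\operatorname{Re}\zeta+w_s^2+O(\rho_s/\ell).\tag{20}$$

If $\zeta\notin\{1,-e^{\pm i\phi}\}$, then $|\operatorname{Re}\zeta|<\cos\phi$. The triangle inequality gives $|\Pi_\zeta|\le\Pi(t)e^{-c\ell}$.

**The two main arcs.** For $\zeta=-e^{\pm i\phi}$, formula (20) gives

$$|\Pi_\zeta|\le C\,\Pi(t)\exp\Bigl(-c\sum_s\rho_s\bigl(1-\cos((s+\tfrac12)\theta)\bigr)\Bigr)\le C\,\Pi(t)e^{-c\ell^3\theta^2}.$$

So only $|\theta|\le\ell^{-7/5}$ matters. There, expansion to first order in $\delta\tau$ and a Riemann sum give

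$$\frac{\Pi_\zeta(\tau)}{\Pi(\tau)}=e^{\pm i\delta\vartheta}+o(1),\qquad\vartheta=\int_{e^{-nt}}^1\frac{2\sin\phi\,dw}{1+2w\cos\phi+w^2}\in[0,\phi].$$

Evaluating the Gaussian integrals, we obtain

$$(-1)^hc_m=\frac{2\,\Pi(t)e^{mt/K}}{K\sqrt{2\pi V}}\bigl(\cos(h\phi-\delta\vartheta)+o(1)\bigr).$$

Finally $|h\phi-\delta\vartheta|\le(\frac{K-1}2+|\delta|)\frac\pi K<\frac\pi2$. So the right side is positive for all large $n$. ∎

## 8. Proof of Theorem 3

Let $\mathfrak u=\mathfrak{sl}_2\otimes x\mathbb C[x]$, graded by degree in $x$. Let $V_j$ be the irreducible $\mathfrak{sl}_2$-module of dimension $2j+1$, placed in degree $j(j+1)/2$.

The Garland–Lepowsky resolution [9] of the trivial module for affine $\mathfrak{sl}_2$ is an exact sequence of graded $\mathfrak{sl}_2$-modules

$$\cdots\to C_1\to C_0\to C_{-1}=\mathbb C\to0,\qquad C_j\cong U(\mathfrak u)\otimes V_j\quad(j\ge0).$$

Record degree by $q$ and weight $2m$ by $z^m$. By the Poincaré–Birkhoff–Witt theorem,

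$$\operatorname{ch}C_j=\frac{q^{j(j+1)/2}z^{-j}(1-z^{2j+1})}{(z,q/z,q;q)_\infty}.$$

By exactness, the series in Theorem 3 equals $(-1)^k+\operatorname{ch}\ker(C_k\to C_{k-1})$. For $n\ge1$, its coefficient of $q^n$ is therefore the character of a finite-dimensional $\mathfrak{sl}_2$-module with even weights. Such a character is a sum of Laurent polynomials $z^{-m}+z^{1-m}+\dots+z^m$. Its coefficients are therefore nonnegative, symmetric and unimodal. ∎
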